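\documentclass[a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\br}{\operatorname{br}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb{E}}

\title{Computing 3/16-Approximate Nash Equilibria\\ of Bimatrix Games in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How small can $\eps$ be if an $\eps$-approximate Nash equilibrium of a bimatrix game is to be found in polynomial time? Deligkas, Fasoulakis and Markakis achieved $\frac13+\delta$, and recent work has lowered this to about $0.309$. We give a deterministic polynomial-time algorithm that achieves $\frac{3}{16}+\delta=0.1875+\delta$, for any constant $\delta>0$. The algorithm solves a sequence of zero-sum games and mixes their solutions. The games are designed so that, when their optimality conditions are added, all terms involving a deviation cancel except for the deviating player's own payoff. The same idea gives $\frac{1}{2e}+\delta\approx 0.184+\delta$ for symmetric equilibria of symmetric games and $\frac{5}{12}+\delta$ for three-player games. The previous bounds for these problems were $1-\frac{1}{\sqrt2}+\delta\approx0.293+\delta$ and $\frac12+\delta$.
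\end{abstract}

\section{Introduction}

Every finite game has a Nash equilibrium~\cite{Nash}, but finding one is PPAD-complete, even with two players~\cite{DGP,CDT}. The standard relaxation normalizes the payoffs to $[0,1]$ and asks for an \emph{$\eps$-approximate Nash equilibrium} ($\eps$-NE), a profile at which no deviation gains more than $\eps$. For every constant $\eps>0$, such a profile can be found in quasi-polynomial time~\cite{LMM}. Under the exponential-time hypothesis for PPAD, quasi-polynomial time is also necessary for some small constant $\eps$~\cite{Rub}. This leaves the question of which constants are attainable in polynomial time.

The first algorithms for bimatrix games gave $3/4$~\cite{KPS}, $1/2$~\cite{DMP09}, $0.382+\delta$~\cite{DMP07} and $0.364$~\cite{BBM}. Tsaknakis and Spirakis~\cite{TS} reached $0.3393+\delta$ by descending to a stationary point of the maximum regret and combining it with the dual solution of a linear program. Deligkas, Fasoulakis and Markakis~\cite{DFM} refined the second step and obtained $\frac13+\delta$. Li and Li~\cite{LL} recently extended this framework to obtain about $0.30954+\delta$, and a further improvement to about $0.30919$, due to Gondauri, is reported in~\cite{TDF}. For symmetric games, Soleymani, Jaillet and Farina~\cite{SJF} improved the $\frac13+\delta$ bound of Kontogiannis and Spirakis~\cite{KS} to $1-\frac1{\sqrt2}+\delta\approx0.2929+\delta$.

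\paragraph*{Our contribution.}
We show that a $(\frac3{16}+\delta)$-NE of any bimatrix game can be computed in polynomial time, for any constant $\delta>0$ (Theorem~\ref{thm:main}). The algorithm does not use stationary points. It rests on three ideas.
\begin{itemize}
\item We solve a sequence of zero-sum games, which we call a \emph{ladder}. Suppose that each player uses her solution from a random round. Then, in a weighted sum over the two players, they earn almost as much as they could by best responding to the opponent's strategy from the \emph{earlier} of the two rounds (Lemma~\ref{lem:ladder}).
\item One ladder serves many profiles at once. Averaging over its suffixes gives a profile whose two regrets sum to at most $\frac1e+\delta$. In a symmetric game this yields a symmetric $(\frac1{2e}+\delta)$-NE (Theorem~\ref{thm:sym}).
\item In a general game we need to bound the larger regret. We let the weights of the ladder vary continuously, and use Brouwer's theorem in constant dimension to charge each profile only to a player whose regret there is largest.
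\end{itemize}
The first idea extends to any fixed number $k$ of players, where it gives the guarantee $1-\frac2k(1-2^{-k})+\delta$ (Theorem~\ref{thm:k}). For $k=3$ this is $\frac5{12}+\delta$, compared with $\frac12+\delta$ in~\cite{LLD}. For large fixed $k$ it improves on the bound of about $1-1.5867/k$ in~\cite{TDF}, although the algorithm there also allows $k$ to grow with the input.

\paragraph*{Further related work.}
Auxiliary zero-sum games are a familiar tool for this problem~\cite{BBM,CDFFJS}. In particular, the first round of a ladder is a weighted version of the game $R-C$ used by Bosse, Byrka and Markakis~\cite{BBM}. The closest algorithm to ours is that of~\cite{SJF}, which also averages the solutions of a sequence of zero-sum games. Apart from the first, the games there are restrictions of the payoff matrix to near-best responses, and the analysis is different. Treating a bimatrix game as the sum of a common-interest part and a zero-sum part is standard; see, e.g.,~\cite{KK}. We handle the common-interest part by responding to the accumulated past, as in fictitious play~\cite{MS}. Weighting the two regrets by a multiplier is also part of the method of~\cite{TS}.

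\section{Preliminaries}

Let $[n]=\{1,\dots,n\}$, let $\Delta^n$ be the set of probability vectors on $[n]$, and write $c^+=\max\{c,0\}$. A bimatrix game is a pair of rational matrices $R,C\in[0,1]^{n\times n}$. Rectangular games can be made square by duplicating strategies. For nonnegative vectors $\x,\y$ we write
\[
\cR(\x,\y)=\x^{\top}R\y,\qquad \cC(\x,\y)=\x^{\top}C\y,\qquad
\br_r(\y)=\max_{\w\in\Delta^n}\cR(\w,\y),\qquad \br_c(\x)=\max_{\z\in\Delta^n}\cC(\x,\z).
\]
The \emph{regrets} of the row and the column player at a profile $(\x,\y)\in\Delta^n\times\Delta^n$ are
\[
\reg_r(\x,\y)=\br_r(\y)-\cR(\x,\y),\qquad \reg_c(\x,\y)=\br_c(\x)-\cC(\x,\y).
\]
The profile is an $\eps$-NE if both are at most $\eps$. The game is \emph{symmetric} if $C=R^\top$, and the profile is symmetric if $\x=\y$.

\begin{lemma}\label{lem:basic}
\emph{(a)} Let $\y_1,\dots,\y_T\in\Delta^n$ and let $\alpha_t,\beta_t,\gamma\ge0$. Then
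\[
\br_r\Big(\sum_t\alpha_t\y_t\Big)\le\gamma\,\br_r\Big(\sum_t\beta_t\y_t\Big)+\sum_t(\alpha_t-\gamma\beta_t)^+,
\]
and the same holds for $\br_c$.

\emph{(b)} Replacing a profile $(\x,\y)$ by $(\x',\y')$ changes each regret by at most $\|\x-\x'\|_1+\|\y-\y'\|_1$.
\end{lemma}
\begin{proof}
Part (a) holds because $0\le\cR(\w,\y_t)\le1$ for every $\w\in\Delta^n$. For (b), write $\reg_r(\x,\y)=\max_{\w}(\w-\x)^\top R\y$ and note that the entries of $R\y$ and of $(\w-\x)^\top R$ lie in $[-1,1]$. The column player is treated in the same way.
\end{proof}

\section{The zero-sum ladder}\label{sec:ladder}

Fix a number of rounds $T$ and two \emph{weight matrices} $M,N\in[0,1]^{T\times T}$. Round $t$ will produce a profile $(\x_t,\y_t)$. The entries $M_{st}$ and $N_{st}$ are the weights that we give to the payoffs of the row and the column player at $(\x_s,\y_t)$. Accordingly, put
\[
W_{st}(\x,\y)=M_{st}\,\cR(\x,\y)+N_{st}\,\cC(\x,\y).
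\]
Given the profiles of the earlier rounds, round $t$ considers the zero-sum game
\begin{equation}\label{eq:phi}
\Phi_t(\x,\y)=\sum_{s<t}\big[W_{ts}(\x,\y_s)-W_{st}(\x_s,\y)\big]+\sum_{s>t}\big[M_{ts}\,\cR(\x,\y)-N_{st}\,\cC(\x,\y)\big],
\end{equation}
in which $\x\in\Delta^n$ maximizes and $\y\in\Delta^n$ minimizes. Since $\Phi_t$ is affine in each argument, this is an $n\times n$ matrix game, and it can be solved by linear programming. We call $(\x_t,\y_t)_{t\in[T]}$ an \emph{$\eta$-ladder} for $(M,N)$ if
\begin{equation}\label{eq:saddle}
\Phi_t(\x_t,\z)-\Phi_t(\w,\y_t)\ge-\eta\qquad\text{for all }t\in[T]\text{ and all }\w,\z\in\Delta^n.
\end{equation}
The following inequality is the basis of all our results.

\begin{lemma}\label{lem:ladder}
Every $\eta$-ladder for $(M,N)$ satisfies
\[
\sum_{s,t}W_{st}(\x_s,\y_t)\ \ge\ \br_r\Big(\sum_{s,t}M_{st}\,\y_{\min\{s,t\}}\Big)+\br_c\Big(\sum_{s,t}N_{st}\,\x_{\min\{s,t\}}\Big)-\tr(M+N)-T\eta .
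\]
\end{lemma}
\begin{proof}
Fix $\w,\z$, add up \eqref{eq:saddle} over all rounds, and group the terms by pairs $s<t$. Round $t$ contributes to this pair the amount
\[
W_{ts}(\x_t,\y_s)+W_{st}(\x_s,\y_t)-W_{ts}(\w,\y_s)-W_{st}(\x_s,\z),
\]
and round $s$ contributes
\[
M_{st}\,\cR(\x_s,\z)-N_{ts}\,\cC(\x_s,\z)-M_{st}\,\cR(\w,\y_s)+N_{ts}\,\cC(\w,\y_s).
\]
The terms in $\cR(\x_s,\z)$ and in $\cC(\w,\y_s)$ cancel. What remains is
\[
\sum_{s\ne t}W_{st}(\x_s,\y_t)\ge\sum_{s<t}\big[(M_{st}+M_{ts})\,\cR(\w,\y_s)+(N_{st}+N_{ts})\,\cC(\x_s,\z)\big]-T\eta .
\]
For the diagonal terms, use $W_{tt}(\x_t,\y_t)\ge0\ge M_{tt}(\cR(\w,\y_t)-1)+N_{tt}(\cC(\x_t,\z)-1)$. Adding these inequalities and maximizing over $\w$ and $\z$ proves the lemma.
\end{proof}

As a first application, let $\x^{(j)}$ and $\y^{(j)}$ be the averages of the strategies from the last $j$ rounds. Choose a random $j\in[T]$ as follows: with probability $\frac12$ take $j=T$, and otherwise take $j$ uniformly. Then draw two of the last $j$ rounds uniformly and independently, and let $M^\circ_{st}$ be the probability of drawing $(s,t)$. Write $H_T=\sum_{i\le T}1/i$.

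\begin{lemma}\label{lem:sum}
Every $T^{-2}$-ladder for $(M^\circ,M^\circ)$ satisfies
\[
\E_j\big[\reg_r(\x^{(j)},\y^{(j)})+\reg_c(\x^{(j)},\y^{(j)})\big]\le\frac1e+\frac{2(H_T+1)}{T}.
\]
\end{lemma}
\begin{proof}
The earlier of the two rounds is the $i$-th from the end with probability
\[
\frac{2i-1}{2T}\Big(\frac1T+\sum_{j=i}^T\frac1{j^2}\Big)\ge\frac{2i-1}{2Ti}=\frac1T-\frac1{2Ti}.
\]
Also, $\tr M^\circ=\E[1/j]=(H_T+1)/(2T)$. Put $F_r=\br_r(\y^{(T)})$ and $F_c=\br_c(\x^{(T)})$. Lemmas~\ref{lem:ladder} and~\ref{lem:basic}(a) give
\[
\E_j\big[\cR(\x^{(j)},\y^{(j)})+\cC(\x^{(j)},\y^{(j)})\big]\ge F_r+F_c-\frac{2(H_T+1)}T.
\]
On the other hand, $\br_r(\y^{(j)})\le\min\{1,F_rT/j\}$ by Lemma~\ref{lem:basic}(a). Hence, with $0\ln0=0$,
\[
\E_j\br_r(\y^{(j)})\le\frac{F_r}2+\frac12\int_0^1\min\Big\{1,\frac{F_r}u\Big\}\,du=F_r-\frac12F_r\ln F_r\le F_r+\frac1{2e}.
\]
Likewise $\E_j\br_c(\x^{(j)})\le F_c+\frac1{2e}$, and the lemma follows by subtraction.
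\end{proof}

\begin{theorem}\label{thm:sym}
A symmetric $(\frac1{2e}+\delta)$-NE of a symmetric bimatrix game can be computed in time polynomial in $1/\delta$ and in the size of the game.
\end{theorem}
\begin{proof}
Take $M=N=M^\circ$, which is a symmetric matrix. If $\x_s=\y_s$ for all $s<t$, then \eqref{eq:phi} shows that $\Phi_t(\x,\y)=-\Phi_t(\y,\x)$. The two players of $\Phi_t$ therefore have the same optimal strategies. Compute one, round it to a probability vector whose entries are multiples of $1/(8T^3n)$, and use the result as both $\x_t$ and $\y_t$. The rounding keeps the bit lengths polynomial, and since $|\Phi_t|\le4T$, we obtain a $T^{-2}$-ladder.

Each profile $(\x^{(j)},\x^{(j)})$ has equal regrets. By Lemma~\ref{lem:sum}, the best of these $T$ profiles has regret at most $\frac1{2e}+(H_T+1)/T$. It suffices to choose $T$ with $(H_T+1)/T\le\delta$.
\end{proof}

\section{The algorithm for general games}\label{sec:main}

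For a general game we do not know the right weight matrices in advance. The algorithm therefore builds ladders for all pairs $(M,N)$ in the cube $\mathcal W=[0,1]^{2T^2}$, in a way that is continuous in $(M,N)$. It then searches through their mixtures. Given $\delta\in(0,1)$, set
\[
\eps=\frac3{16},\qquad K=\lceil11/\delta\rceil,\qquad T=21K^3,\qquad\eta=\frac1{KT}.
\]

\begin{tcolorbox}[title={Ladder Phase}]
\textbf{Input:} The game $(R,C)$.\\
\textbf{Output:} Maps $\x_t,\y_t:\mathcal W\to\Delta^n$ for $t\in[T]$.

\smallskip
Set $\ell_0=1$. For $t=1,\dots,T$:\\
\textbf{1.} Set $h_t=\eta/(32T\ell_{t-1})$ and $\ell_t=4T^2/h_t$.\\
\textbf{2.} At each point $(M,N)$ of the grid of mesh $h_t$ in $\mathcal W$, form the game $\Phi_t$ from the strategies $\x_s(M,N),\y_s(M,N)$ with $s<t$, and solve it.\\
\textbf{3.} Round the optimal strategies to probability vectors whose entries are multiples of $\eta/(32Tn)$, and store them as $\x_t(M,N)$ and $\y_t(M,N)$.\\
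\textbf{4.} Extend $\x_t$ and $\y_t$ to $\mathcal W$ by multilinear interpolation in each grid cell.
\end{tcolorbox}

\begin{tcolorbox}[title={Mixing Phase}]
\textbf{Input:} The maps $\x_t,\y_t$ from the Ladder phase.

\smallskip
\textbf{1.} For each point $(M,N)$ of the grid of mesh $1/(K\ell_T)$ in $\mathcal W$, and all $\alpha,\beta\in\Delta^T$ whose entries are multiples of $1/(KT)$, form the profile
\[
\Big(\sum_t\alpha_t\,\x_t(M,N),\ \sum_t\beta_t\,\y_t(M,N)\Big).
\]
\textbf{2.} Among these profiles, return one whose larger regret is smallest.
\end{tcolorbox}

\begin{theorem}\label{thm:main}
The algorithm returns a $(\frac3{16}+\delta)$-NE of every bimatrix game. Its running time is $2^{\mathrm{poly}(1/\delta)}$ times a fixed polynomial in the size of the game. In particular, it runs in polynomial time for any constant $\delta>0$.
\end{theorem}

\noindent\textbf{Intuition and Roadmap.}
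Lemma~\ref{lem:sum} is not enough for a general game, because some suffixes may be bad only for the row player and the others only for the column player. We therefore use two distributions over profiles: $\pi_r$ averages the row regret and $\pi_c$ averages the column regret. We want each to be supported, up to a small error, on profiles at which its own player has the larger regret. Which player this is depends on the ladder, and the ladder depends on the two distributions. A fixed-point argument resolves this circularity, provided that the averaging bound holds for \emph{every} way of dividing the suffixes between the players.

Section~\ref{sec:cont} shows that the ladders are continuous in the weights. Section~\ref{sec:tails} adapts the two players' distributions over rounds to an arbitrary division of the suffixes. The division is stopped when one player has used $7/16$ of her probability mass. All the weight that $\pi_r$ and $\pi_c$ have left at that point goes to a single \emph{final profile}, constructed in Section~\ref{sec:final}. The constant $3/16$ comes from the requirement that this one profile serve both players. Section~\ref{sec:avg} proves the averaging bound, and Section~\ref{sec:fix} applies Brouwer's theorem. The objects of Sections~\ref{sec:tails}--\ref{sec:fix} occur only in the analysis.

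\subsection{Properties of the Ladder phase}\label{sec:cont}

\begin{lemma}\label{lem:cont}
The maps $\x_t,\y_t$ are $\ell_t$-Lipschitz from the maximum norm to the $1$-norm. For every $(M,N)\in\mathcal W$, their values form an $\eta$-ladder for $(M,N)$. The two phases run within the time stated in Theorem~\ref{thm:main}.
\end{lemma}
\begin{proof}
Inside a grid cell, each of the $2T^2$ partial derivatives of $\x_t$ or $\y_t$ has $1$-norm at most $2/h_t$. This gives the Lipschitz bound.

By \eqref{eq:phi}, $\Phi_t(\x,\y)$ is a signed sum of at most $4T$ terms. Each term is an entry of $M$ or $N$ times a payoff that involves at most one earlier strategy. Thus $|\Phi_t|\le4T$, and $\Phi_t(\x,\y)$ is $8T\ell_{t-1}$-Lipschitz in $(M,N)$. The rounding moves each strategy by at most $\eta/(32T)$ in the $1$-norm, so at a grid point \eqref{eq:saddle} holds for round $t$ with error $\eta/4$. Moving $(M,N)$ within a cell changes $\Phi_t$ by at most $\eta/4$. Hence the profile stored at any corner of a cell satisfies \eqref{eq:saddle} at every point of that cell. For fixed $\Phi_t$, the profiles satisfying \eqref{eq:saddle} form a convex set, so the interpolated profile satisfies it too.

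Finally, $\ell_t=(128T^3/\eta)^t$. So the number of linear programs and the number of profiles examined are both $2^{\mathrm{poly}(1/\delta)}$. Because of the rounding, all numbers have bit length polynomial in $1/\delta$ and in the size of the game.
\end{proof}

\subsection{The suffix profiles}\label{sec:tails}

It is convenient to describe mixtures of rounds in continuous time. A \emph{clock} is a random variable with values in $(0,3]$, which we identify with its survival function $S(u)=\Pr[\text{clock}>u]$. A clock that shows $u$ \emph{selects} round $\lceil Tu/3\rceil$. A \emph{candidate} $\omega$ is a pair $(X_\omega,Y_\omega)$ of independent clocks, one for each player. Given a ladder, the candidate defines a profile $(\x^\omega,\y^\omega)$, in which each player uses her strategy from the round that her clock selects. We write $\reg_r(\omega)$ and $\reg_c(\omega)$ for the regrets at this profile. Note that the earlier of the two clocks has survival function $X_\omega Y_\omega$.

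Our candidates depend on a parameter $\kappa=(\kappa_0,\dots,\kappa_{K+1})\in[0,1]^{K+2}$, whose coordinates are the shares of weight given to the row player. For $k\in[K]$, let $\lambda(u)=\kappa_k$ on the interval $[2(k-1)/K,\,2k/K)$. Define continuous functions $p,q$ on $[0,2]$ by
\begin{equation}\label{eq:ode}
q=1-p,\qquad p(0)=\frac1K+\Big(1-\frac2K\Big)\kappa_0,\qquad p'=(2\lambda-1)\,pq .
\end{equation}
In other words, $\ln(p/q)$ is piecewise linear with slope $2\lambda-1$. In particular $0<p<1$. Put
\[
X(u)=\exp\Big(-\int_0^uq\Big),\qquad Y(u)=\exp\Big(-\int_0^up\Big)\qquad(0\le u\le\tau),
\]
where $\tau$ is the time at which $\min\{X,Y\}$ reaches $9/16$. Since $X(u)Y(u)=e^{-u}$, this time exists and satisfies $e^{-\tau}\ge81/256$, so $\tau<2$. It is continuous in $\kappa$, because $X$ and $Y$ are strictly decreasing. We record the state at time $\tau$ as
\[
P=p(\tau),\qquad Q=q(\tau),\qquad I=\int_0^\tau pq,\qquad a=\frac{\eps}{Y(\tau)},\qquad b=\frac{\eps}{X(\tau)}.
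\]
Thus $a,b\in[\frac3{16},\frac13]$ and $\max\{a,b\}=\frac13$. For $v\in[0,1]$ define
\[
\xi(v)=\frac v{Q+Pv},\qquad\zeta(v)=\frac v{P+Qv},\qquad G(v)=\frac v{(Q+Pv)(P+Qv)}.
\]
The functions $\xi$ and $\zeta$ increase from $0$ to $1$, and
\begin{equation}\label{eq:cap}
P\,\xi\zeta+Q\,G=\zeta,\qquad Q\,\xi\zeta+P\,G=\xi .
\end{equation}
We complete $X$ and $Y$ to clocks by keeping them constant on $[\tau,2]$ and setting
\[
X(u)=X(\tau)\,\xi(3-u),\qquad Y(u)=Y(\tau)\,\zeta(3-u)\qquad(2\le u\le3).
\]
For $\sigma\in[0,\tau]$, the \emph{suffix} $\sigma$ is the candidate obtained by conditioning both clocks to exceed $\sigma$:
\[
X_\sigma=\min\{1,X/X(\sigma)\},\qquad Y_\sigma=\min\{1,Y/Y(\sigma)\}.
\]
All these definitions treat the players symmetrically. Replacing every $\kappa_k$ by $1-\kappa_k$ exchanges $(p,P,X,\xi,b)$ with $(q,Q,Y,\zeta,a)$.

\subsection{The final profile}\label{sec:final}

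In view of \eqref{eq:cap}, we look for two clocks whose survival functions multiply to $G$. Each must also stay close enough to $\xi$ or $\zeta$ to limit the opponent's best-response payoff. We begin with two bounds on $I$.

\begin{lemma}\label{lem:I}
We have $I<\min\{P,Q\}$. Moreover, for every real $\theta$,
\begin{equation}\label{eq:I}
I\le\theta^2\ln\frac{16a}3+(1-\theta)^2\ln\frac{16b}3 .
\end{equation}
\end{lemma}
\begin{proof}
Since $|q'|\le pq$, we have $q(u)\le Q+\int_u^\tau pq$. Therefore
\[
\ln\frac{16}9\ge\int_0^\tau p\ge\int_0^\tau\frac{p(u)q(u)}{Q+\int_u^\tau pq}\,du=\ln\Big(1+\frac IQ\Big),
\]
so $I\le\frac79Q$. By symmetry $I\le\frac79P$. For \eqref{eq:I}, integrate the inequality $\theta^2p+(1-\theta)^2q-pq=(\theta-q)^2\ge0$ over $[0,\tau]$.
\end{proof}

Consider the affine functions
\[
A(v)=\frac{a(P+Qv)+(Q-I)v}{Q},\qquad B(v)=\frac{b(Q+Pv)+(P-I)v}{P},
\]
whose coefficients are positive by Lemma~\ref{lem:I}. The next two lemmas contain all the numerical work of the proof. Both use $\ln\frac{16}9<0.576$ and the following consequence of the AM--GM inequality, valid for nonnegative numbers:
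\begin{equation}\label{eq:amgm}
(c_0+c_1v)(d_0+d_1v)\ge\big(\sqrt{c_0d_1}+\sqrt{c_1d_0}\,\big)^2\,v .
\end{equation}
In particular, $(P+Qv)(Q+Pv)\ge v$.

\begin{lemma}\label{lem:one}
For all $v\in[0,1]$ we have $A(v)(Q+Pv)\ge v$ and $B(v)(P+Qv)\ge v$.
\end{lemma}
\begin{proof}
By symmetry it suffices to prove the first inequality. If $a\ge Q$, then $A(v)\ge P+Qv$ and we are done. Otherwise let $c=\sqrt{a/Q}<1$. By \eqref{eq:amgm}, it is enough to show that $Pc+\sqrt{Q^2c^2+Q-I}\ge1$. Since $P+Q=1$, this is equivalent to
\[
I\le Q^2c^2+Q-(1-Pc)^2=a-P(1-c)^2 .
\]
Let $r=a^{1/3}$, so that $r\in[0.5,0.7]$. The AM--GM inequality gives
\[
r+\big(P(1-c)^2\big)^{1/3}=(Qc^2)^{1/3}+\big(P(1-c)^2\big)^{1/3}\le\frac{Q+2c}3+\frac{P+2(1-c)}3=1 .
\]
Hence it suffices to show that $I\le r^3-(1-r)^3$. By \eqref{eq:I} with $\theta=\frac35$ and $b\le\frac13$, this holds if
\[
g(r)=r^3-(1-r)^3-0.36\ln\frac{16r^3}3-0.0922
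\]
is positive. On $[0.5,0.7]$ we have $g''(r)=12r-6+1.08/r^2>0$, so $g$ lies above its tangent at $0.65$. There,
\[
g(0.65)>0.23175-0.1375-0.0922>0.002,\qquad g'(0.65)=1.635-\frac{1.08}{0.65}\in(-0.03,0).
\]
Thus $g(r)>0.002-0.03\cdot0.05>0$ on the whole interval.
\end{proof}

\begin{lemma}\label{lem:two}
For all $v\in[0,1]$ we have $A(v)B(v)\ge v$.
\end{lemma}
\begin{proof}
By \eqref{eq:amgm}, it suffices to show that $U_0+V_0\ge1$, where
\[
U_0=\sqrt{a(bP+P-I)/Q},\qquad V_0=\sqrt{b(aQ+Q-I)/P}.
\]
We have $U_0^2+aI=a(1+b-I)P/Q$ and $V_0^2+bI=b(1+a-I)Q/P$. Hence
\[
(U_0^2+aI)(V_0^2+bI)=ab\,(1+a-I)(1+b-I).
\]
Suppose that $U_0+V_0<1$. Replacing $(U_0,V_0)$ by $(U,V)=(U_0,1-U_0)$ strictly increases the left-hand side. Expanding and cancelling $abI^2$, we get
\begin{equation}\label{eq:bad}
U^2V^2+I\big[bU^2+aV^2+ab(2+a+b)\big]>ab(1+a)(1+b).
\end{equation}
We show that \eqref{eq:bad} is false for all $U,V\ge0$ with $U+V=1$.

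By symmetry, assume that $b=\frac13$ and $a=\frac{1-z}3$, where $0\le z\le\frac7{16}$. Apply \eqref{eq:I} with $\theta=\frac12+\frac{2z}5$, and use $\ln(1-z)\le-z-\frac{z^2}2$ and $\theta^2\ge\frac14+\frac{2z}5$. This gives
\[
I\le0.576\Big(\frac12+\frac{8z^2}{25}\Big)-\Big(\frac14+\frac{2z}5\Big)\Big(z+\frac{z^2}2\Big)\le J:=0.288-\frac z4-\frac{z^2}3 .
\]
Write $U=\frac12+d$ and $V=\frac12-d$. Then $U^2V^2=(\frac14-d^2)^2\le\frac1{16}-\frac{d^2}4$, so the left-hand side of \eqref{eq:bad} is at most
\[
\frac1{16}+I\Big[\frac{a+b}4+ab(2+a+b)\Big]+\Big[\frac{Iz}3\,d-\Big(\frac14-I(a+b)\Big)d^2\Big].
\]
The first bracket equals $(50-45z+4z^2)/108$. For the second, observe that
\[
I(a+b)+\frac{4Iz}3=I\Big(\frac23+z\Big)\le\Big(0.288-\frac z4\Big)\Big(\frac23+z\Big)\le0.192+0.122z<\frac14 .
\]
So the second bracket is at most $\frac{Iz}3(d-4d^2)\le\frac{Iz}{48}$. Since $4z^2\le\frac74z$, the left-hand side of \eqref{eq:bad} is at most $\frac1{16}+J(50-41z)/108$. The right-hand side equals $4(1-z)(4-z)/81$, and
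\begin{align*}
6480\Big[\frac{4(1-z)(4-z)}{81}-\frac1{16}-\frac{J(50-41z)}{108}\Big]
&=11-141.52z+705z^2-820z^3\\
&=820\Big(\frac12-z\Big)\Big(z-\frac1{10}\Big)^2+\big(131z^2-51.32z+6.9\big).
\end{align*}
The first term in the last line is nonnegative. The second is positive, because $51.32^2<4\cdot131\cdot6.9$. This contradicts \eqref{eq:bad}.
\end{proof}

We can now factor $G$.

\begin{lemma}\label{lem:split}
There are nondecreasing functions $\mu,\nu:[0,1]\to[0,1]$, continuous on $(0,1]$, with $\mu(0)=\nu(0)=0$, $\mu(1)=\nu(1)=1$ and $\mu\nu=G$, such that:
\begin{enumerate}
\item[\emph{(a)}] $\nu$ is a concave function of $\zeta$, and $Q\nu\le a+(Q-I)\zeta$;
\item[\emph{(b)}] $\mu$ is a concave function of $\xi$, and $P\mu\le b+(P-I)\xi$;
\item[\emph{(c)}] for each $v$, the values $\mu(v)$ and $\nu(v)$ are continuous in $\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
The functions $\bar A(v)=\min\{A(v),P+Qv\}$ and $\bar B(v)=\min\{B(v),Q+Pv\}$ are positive and concave on $[0,1]$, and at most $1$. Lemmas~\ref{lem:one} and~\ref{lem:two}, together with $(P+Qv)(Q+Pv)\ge v$, show that $\bar A(v)\bar B(v)\ge v$. Let $\psi$ be the least concave majorant of $v/\bar B(v)$ on $[0,1]$, and let $\chi(v)=v/\psi(v)$ for $v>0$. These functions are continuous and satisfy
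\[
\psi\le\bar A\le1,\qquad\chi\le\bar B\le1,\qquad\psi(v)\chi(v)=v .
\]
It follows that $\psi(1)=\chi(1)=1$. Being concave and maximal at $1$, the function $\psi$ is nondecreasing.

We claim that $\chi$ is also concave. Let $v_0\in(0,1)$. If $\psi(v_0)=v_0/\bar B(v_0)$, then the concave function $\bar B$ touches $\chi$ from above at $v_0$. Otherwise, $\psi(v)=c_0+c_1v$ near $v_0$. Here $c_0,c_1\ge0$, since $\psi$ is nonnegative, concave and nondecreasing, so $\chi(v)=v/(c_0+c_1v)$ is concave near $v_0$. In both cases an affine function touches $\chi$ from above in a neighbourhood of $v_0$. Now suppose that $\chi$ dipped below one of its chords. Take $v_0$ to be the leftmost minimizer of $\chi$ minus the chord, between the endpoints of the chord. The touching function would force this difference to be constant near $v_0$, a contradiction. This proves the claim.

Set $\mu(0)=\nu(0)=0$, and for $v>0$ set
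\[
\nu(v)=\frac{\psi(v)}{P+Qv},\qquad\mu(v)=\frac{\chi(v)}{Q+Pv}.
\]
Then $\mu\nu=G$, and $\psi\le\bar A$ says precisely that $\nu\le1$ and $Q\nu\le a+(Q-I)\zeta$. The function $\psi$ is an infimum of affine functions $c_0+c_1v$, and
\[
\frac{c_0+c_1v}{P+Qv}=c_0\,\frac{1-Q\zeta(v)}P+c_1\,\zeta(v)
\]
is affine in $\zeta$. Hence $\nu$ is concave in $\zeta$ for $v>0$. As $\nu\ge0$, concavity extends to the endpoint $v=0$. Since $\nu\le1=\nu(1)$, it is also nondecreasing. The same argument applies to $\mu$. Finally, (c) holds because taking the least concave majorant does not increase distances in the supremum norm.
\end{proof}

The \emph{final candidate}, denoted by $\star$, has $X_\star=Y_\star=1$ on $[0,2]$, and
\[
X_\star(u)=\mu(3-u),\qquad Y_\star(u)=\nu(3-u)\qquad(2\le u\le3).
\]

\subsection{Bounding the average regret}\label{sec:avg}

Define two measures on the set of candidates $[0,\tau]\cup\{\star\}$ as follows.
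\[
\begin{array}{c|ccc}
 & \text{mass at the suffix }0 & \text{density on }(0,\tau) & \text{mass at }\star\\ \hline
\pi_r & p(0) & 2\lambda\,pq\,Y & Q\,Y(\tau)\\
\pi_c & q(0) & 2(1-\lambda)\,pq\,X & P\,X(\tau)
\end{array}
\]
By \eqref{eq:ode}, the following identities hold on $(0,\tau)$, away from the jumps of $\lambda$:
\begin{equation}\label{eq:ids}
p'+pq=2\lambda pq,\qquad(qY)'=-2\lambda pq\,Y,\qquad(p/X)'=2\lambda pq/X .
\end{equation}
The second identity shows that $\pi_r$ has total mass $p(0)+q(0)=1$. By symmetry, $\pi_c$ is also a probability measure. The next lemma is the reason for these definitions.

\begin{lemma}\label{lem:min}
For all $u\in[0,3]$,
\[
\E_{\omega\sim\pi_r}\big[X_\omega(u)Y_\omega(u)\big]=Y(u),\qquad\E_{\omega\sim\pi_c}\big[X_\omega(u)Y_\omega(u)\big]=X(u).
\]
\end{lemma}
\begin{proof}
Let $u\le\tau$. By the third identity in \eqref{eq:ids},
\[
\int_{[0,u]}\frac{d\pi_r(\sigma)}{X(\sigma)Y(\sigma)}=\frac{p(u)}{X(u)} .
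\]
So the suffixes $\sigma\le u$ contribute $p(u)Y(u)$ to the first expectation. All other candidates have $X_\omega(u)Y_\omega(u)=1$, and their total mass is $q(u)Y(u)$ by the second identity. The sum is $Y(u)$.

Nothing changes on $[\tau,2]$. At $u=3-v\in[2,3]$, the suffixes contribute $PY(\tau)\xi(v)\zeta(v)$ and the final candidate contributes $QY(\tau)G(v)$. By \eqref{eq:cap}, the sum is $Y(\tau)\zeta(v)=Y(u)$. The proof for $\pi_c$ is symmetric.
\end{proof}

\begin{lemma}\label{lem:br}
For every ladder,
\[
\E_{\omega\sim\pi_r}\br_r(\y^\omega)\le\br_r(\y^0)+\eps,\qquad\E_{\omega\sim\pi_c}\br_c(\x^\omega)\le\br_c(\x^0)+\eps .
\]
\end{lemma}
\begin{proof}
Let $F=\br_r(\y^0)$. Lemma~\ref{lem:basic}(a) gives $\br_r(\y^\sigma)\le F/Y(\sigma)$. By the first identity in \eqref{eq:ids}, the suffixes therefore contribute at most
\[
F\Big(p(0)+\int_0^\tau2\lambda pq\Big)=F\,(P+I).
\]
Now let $\gamma=1-I/Q>0$. By Lemma~\ref{lem:split}(a), the function $\nu-\gamma\zeta$ is concave in $\zeta$, starts at $0$, and never exceeds $a/Q$. It first rises and then falls, so its positive increments over any partition of $[0,1]$ sum to at most $a/Q$. The probabilities with which $Y_\star$ and $Y_\tau$ select the rounds are the increments of $\nu$ and $\zeta$ over one such partition. Hence Lemma~\ref{lem:basic}(a) gives
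\[
\br_r(\y^\star)\le\gamma\,\br_r(\y^\tau)+\frac aQ\le\frac{\gamma F}{Y(\tau)}+\frac aQ .
\]
After multiplying by $QY(\tau)$, we see that the final candidate contributes at most $F(Q-I)+\eps$. The total is $F+\eps$. The second inequality follows in the same way from Lemma~\ref{lem:split}(b).
\end{proof}

\begin{lemma}\label{lem:trace}
The two clocks of any candidate select the same round with probability at most $1/K$.
\end{lemma}
\begin{proof}
By \eqref{eq:ode} we have $|(\ln pq)'|\le1$, so $PQ\ge e^{-\tau}p(0)q(0)\ge\frac{81}{256}\cdot\frac1{2K}\ge\frac1{7K}$. Next, $\xi'\le1/Q$ and $\zeta'\le1/P$. Hence $(\xi\zeta)'\le1/(PQ)$, and $G'\le\zeta'/Q\le1/(PQ)$ by \eqref{eq:cap}. On $[0,\tau]$ we have $X_\sigma(u)Y_\sigma(u)=\min\{1,e^{\sigma-u}\}$. It follows that, for every candidate, the earlier clock has density at most $7K$. It thus selects any given round with probability at most $21K/T=1/K^2$.

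If the two clocks select round $t$ with probabilities $\alpha_t$ and $\beta_t$, this implies $\alpha_t\beta_t\le1/K^2$. Therefore $\sum_t\alpha_t\beta_t\le\frac1K\sum_t\sqrt{\alpha_t\beta_t}\le\frac1K$.
\end{proof}

We now choose the weight matrices. Let $D^\omega_{st}$ be the probability that the row clock of $\omega$ selects round $s$ and its column clock selects round $t$. Put $\Lambda=\kappa_{K+1}$ and
\[
M(\kappa)=\Lambda\,\E_{\omega\sim\pi_r}D^\omega,\qquad N(\kappa)=(1-\Lambda)\,\E_{\omega\sim\pi_c}D^\omega .
\]
By the explicit formulas of Section~\ref{sec:tails} and by Lemma~\ref{lem:split}(c), these matrices are continuous in $\kappa$. From now on, the candidates for the parameter $\kappa$ are evaluated on the ladder that the Ladder phase assigns to $(M(\kappa),N(\kappa))$.

\begin{lemma}\label{lem:avg}
For every $\kappa\in[0,1]^{K+2}$,
\[
\Lambda\,\E_{\omega\sim\pi_r}\reg_r(\omega)+(1-\Lambda)\,\E_{\omega\sim\pi_c}\reg_c(\omega)\le\eps+\frac2K .
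\]
\end{lemma}
\begin{proof}
Lemma~\ref{lem:min} says that the earlier clock has the law $Y$ under $\pi_r$ and the law $X$ under $\pi_c$. Hence $\sum_{s,t}M_{st}\y_{\min\{s,t\}}=\Lambda\y^0$ and $\sum_{s,t}N_{st}\x_{\min\{s,t\}}=(1-\Lambda)\x^0$. Also, $\tr(M+N)\le1/K$ by Lemma~\ref{lem:trace}, and $T\eta=1/K$. So Lemma~\ref{lem:ladder} gives
\[
\Lambda\,\E_{\pi_r}\cR(\x^\omega,\y^\omega)+(1-\Lambda)\,\E_{\pi_c}\cC(\x^\omega,\y^\omega)\ge\Lambda\,\br_r(\y^0)+(1-\Lambda)\,\br_c(\x^0)-\frac2K .
\]
Subtract this from the corresponding combination of the two inequalities of Lemma~\ref{lem:br}.
\end{proof}

\subsection{From the average regret to the larger regret}\label{sec:fix}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The running time was bounded in Lemma~\ref{lem:cont}. To bound the regret, associate a candidate $\omega_k$ with each coordinate of $\kappa$:
\[
\omega_0=0,\qquad\omega_k=\min\{\tau,\,2(k-1)/K\}\quad(k\in[K]),\qquad\omega_{K+1}=\star .
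\]
Consider the map of $[0,1]^{K+2}$ to itself that replaces each $\kappa_k$ by the point of $[0,1]$ nearest to
\[
\kappa_k+\reg_r(\omega_k)-\reg_c(\omega_k).
\]
The ladder and the probabilities of selecting each round are continuous in $\kappa$, so the map is continuous. By Brouwer's theorem it has a fixed point $\kappa$. At this point, let
\[
\rho=\min_k\ \max\{\reg_r(\omega_k),\reg_c(\omega_k)\}.
\]
If $\kappa_k>0$, the fixed-point condition forces $\reg_r(\omega_k)\ge\reg_c(\omega_k)$, and hence $\reg_r(\omega_k)\ge\rho$. Similarly, if $\kappa_k<1$, then $\reg_c(\omega_k)\ge\rho$.

Suppose that $\Lambda>0$. We examine the three parts of $\pi_r$.
\begin{itemize}
\item Since $\kappa_{K+1}>0$, the final candidate has $\reg_r(\star)\ge\rho$.
\item If $\kappa_0>0$, the suffix $0$ has row regret at least $\rho$. Otherwise its mass is only $p(0)=1/K$.
\item Let $\sigma\in(0,\tau)$ be a point of positive density, and let $k\in[K]$ be the index of the interval that contains it. Then $\kappa_k>0$ and $0\le\sigma-\omega_k\le2/K$. The clocks of $\sigma$ are those of $\omega_k$ conditioned to exceed $\sigma$, so
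\[
\|\x^\sigma-\x^{\omega_k}\|_1+\|\y^\sigma-\y^{\omega_k}\|_1\le2\Big(1-\frac{X(\sigma)}{X(\omega_k)}\Big)+2\Big(1-\frac{Y(\sigma)}{Y(\omega_k)}\Big)\le2\int_{\omega_k}^\sigma(q+p)\le\frac4K .
\]
By Lemma~\ref{lem:basic}(b), $\reg_r(\sigma)\ge\rho-4/K$.
\end{itemize}
Since regrets lie in $[0,1]$, it follows that $\E_{\pi_r}\reg_r\ge\rho-5/K$ whenever $\Lambda>0$. In the same way, $\E_{\pi_c}\reg_c\ge\rho-5/K$ whenever $\Lambda<1$. Lemma~\ref{lem:avg} now gives $\rho\le\eps+7/K$. Thus some mixture of the ladder for $(M(\kappa),N(\kappa))$ is an $(\eps+7/K)$-NE.

It remains to move this profile onto the grids of the Mixing phase. By Lemma~\ref{lem:cont}, rounding $(M,N)$ moves each player's strategy by at most $1/K$ in the $1$-norm. Rounding her mixture weights moves it by at most another $1/K$. By Lemma~\ref{lem:basic}(b), the Mixing phase therefore examines a profile at which both regrets are at most $\eps+11/K\le\frac3{16}+\delta$.
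\end{proof}

\section{Games with more than two players}

The cancellation behind Lemma~\ref{lem:ladder} can be arranged separately for each pair of players. Here we use it only with uniform weights on the rounds.

\begin{theorem}\label{thm:k}
For any constants $k\ge2$ and $\delta>0$, a $\big(1-\frac2k(1-2^{-k})+\delta\big)$-NE of a $k$-player normal-form game with payoffs in $[0,1]$ can be computed in polynomial time.
\end{theorem}
\begin{proof}
Let $u_1,\dots,u_k$ be the payoff functions, extended multilinearly to nonnegative vectors. For $\lambda\in[0,1]^k$, put $W=\sum_i\lambda_iu_i$. We construct profiles $\x^1,\dots,\x^T$. In an expression such as $u_i(\x_i,\w_j\mid t)$, each player $l$ who is not displayed uses the vector $\frac1T\sum_{s<t}\x_l^s$. For two profiles $\x,\w$, define
\[
\Psi_t(\x,\w)=\sum_i\big[W(\x_i\mid t)-W(\w_i\mid t)\big]+\Big(1-\frac tT\Big)\sum_{i\ne j}\lambda_i\big[u_i(\x_i,\w_j\mid t)-u_i(\w_i,\x_j\mid t)\big],
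\]
where the last sum is over ordered pairs. This function is affine in each of $\x$ and $\w$, and $\Psi_t(\x,\w)=-\Psi_t(\w,\x)$. By the minimax theorem, some $\x$ satisfies $\Psi_t(\x,\w)\ge0$ for all $\w$. The minimum over $\w$ splits over the players, so a linear program of polynomial size finds such an $\x$.

The function $\Psi_t$ is Lipschitz in $\lambda$ and, in the $1$-norm, in the earlier profiles, with a constant that depends only on $k$. We can therefore round and interpolate on successively finer grids in $[0,1]^k$, as in Lemma~\ref{lem:cont}. This gives Lipschitz maps $\lambda\mapsto\x^t$ with $\Psi_t(\x^t,\w)\ge-1/T$ for all $\w$. The Lipschitz constants and the number of linear programs depend only on $k$ and $T$.

Let $\bar\x_i=\frac1T\sum_t\x_i^t$. Expand by multilinearity and keep only the terms in which the latest round is used by a single player. As payoffs are nonnegative, we get
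\[
W(\bar\x)\ge\frac1T\sum_t\sum_iW(\x_i^t\mid t),\qquad W(\w_i\mid t)\ge\frac1T\sum_{s<t}\sum_{j\ne i}W(\w_i,\x_j^s\mid s).
\]
Sum the second inequality over $t$ and $i$, use $W\ge\lambda_iu_i+\lambda_ju_j$, and exchange the names $i$ and $j$ in the terms $\lambda_ju_j$. This gives
\[
\sum_t\sum_iW(\w_i\mid t)\ge\sum_t\Big(1-\frac tT\Big)\sum_{i\ne j}\lambda_i\big[u_i(\w_i,\x_j^t\mid t)+u_i(\x_i^t,\w_j\mid t)\big].
\]
Now average the inequalities $\Psi_t(\x^t,\w)\ge-1/T$ over $t$. The terms $u_i(\x_i^t,\w_j\mid t)$ cancel, and we obtain
\begin{equation}\label{eq:k}
W(\bar\x)\ge\sum_i\lambda_i\cdot\frac1T\sum_t2\Big(1-\frac tT\Big)\sum_{j\ne i}u_i(\w_i,\x_j^t\mid t)-\frac1T .
\end{equation}

Let each $\w_i$ be a best response to $\bar\x_{-i}$. Let the $k-1$ opponents of player $i$ draw their rounds uniformly and independently. Denote the latest of these rounds by $mT$, and let $Z_i\in[0,1]$ be the payoff of $\w_i$ against the strategies of the rounds drawn. The best-response payoff of player $i$ is $\E Z_i$. The factor multiplying $\lambda_i$ in \eqref{eq:k} is the expectation of $2(1-m)Z_i$ restricted to the event that the latest round is drawn only once. This event fails with probability at most $k^2/T$. Hence, for $\lambda\in\Delta^k$,
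\[
\sum_i\lambda_i\reg_i(\bar\x)\le\E(2m-1)^++\frac{k^2+1}T\le\int_{1/2}^12(1-v^{k-1})\,dv+\frac{k^2+3}T=1-\frac2k(1-2^{-k})+\frac{k^2+3}T .
\]
Finally, apply Brouwer's theorem to the map that sends $\lambda$ to the Euclidean projection of $\lambda+(\reg_i(\bar\x))_{i\in[k]}$ onto $\Delta^k$. A fixed point is supported on players of maximum regret, so at that point the left-hand side above is the maximum regret. Take $T\ge2(k^2+3)/\delta$. Since $\bar\x$ is Lipschitz in $\lambda$, a search over a grid of constant size finds the required profile.
\end{proof}

\section{Discussion}

We have lowered the polynomial-time guarantee for bimatrix games from about $0.309$ to $0.1875+\delta$. We do not determine the best possible constant, and we do not claim that any of our bounds is optimal. The lower bound of~\cite{Rub} concerns a small unspecified constant.

Two more specific questions remain open. The first is whether the bound $\frac1{2e}\approx0.1839$ holds for all bimatrix games. By Lemma~\ref{lem:sum} it holds for the mean of the two regrets, and our passage to the larger regret loses less than $0.004$. The second concerns the dependence on $\delta$. The algorithm of Theorem~\ref{thm:sym}, like those of~\cite{TS,DFM,LL}, is polynomial in $1/\delta$. The algorithm of Theorem~\ref{thm:main} searches exhaustively for the weights, and its constant factor is very large. A direct way of finding good weights would be needed to make it practical.

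\begin{thebibliography}{99}

\bibitem{BBM}
H.~Bosse, J.~Byrka, and E.~Markakis.
New algorithms for approximate Nash equilibria in bimatrix games.
\emph{Theoretical Computer Science}, 411(1):164--173, 2010.

\bibitem{CDT}
X.~Chen, X.~Deng, and S.-H. Teng.
Settling the complexity of computing two-player Nash equilibria.
\emph{Journal of the ACM}, 56(3), 2009.

\bibitem{CDFFJS}
A.~Czumaj, A.~Deligkas, M.~Fasoulakis, J.~Fearnley, M.~Jurdzi\'nski, and R.~Savani.
Distributed methods for computing approximate equilibria.
\emph{Algorithmica}, 81(3):1205--1231, 2019.

\bibitem{DGP}
C.~Daskalakis, P.~W. Goldberg, and C.~H. Papadimitriou.
The complexity of computing a Nash equilibrium.
In \emph{Proceedings of STOC}, pages 71--78, 2006.

\bibitem{DMP07}
C.~Daskalakis, A.~Mehta, and C.~Papadimitriou.
Progress in approximate Nash equilibria.
In \emph{Proceedings of EC}, pages 355--358, 2007.

\bibitem{DMP09}
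C.~Daskalakis, A.~Mehta, and C.~Papadimitriou.
A note on approximate Nash equilibria.
\emph{Theoretical Computer Science}, 410(17):1581--1588, 2009.

\bibitem{DFM}
A.~Deligkas, M.~Fasoulakis, and E.~Markakis.
A polynomial-time algorithm for 1/3-approximate Nash equilibria in bimatrix games.
In \emph{Proceedings of ESA}, 2022. arXiv:2204.11525.

\bibitem{KK}
A.~Kalai and E.~Kalai.
Cooperation in strategic games revisited.
\emph{Quarterly Journal of Economics}, 128(2):917--966, 2013.

\bibitem{KPS}
S.~C. Kontogiannis, P.~N. Panagopoulou, and P.~G. Spirakis.
Polynomial algorithms for approximating Nash equilibria of bimatrix games.
In \emph{Proceedings of WINE}, pages 286--296, 2006.

\bibitem{KS}
S.~C. Kontogiannis and P.~G. Spirakis.
Approximability of symmetric bimatrix games and related experiments.
In \emph{Proceedings of SEA}, pages 1--20, 2011.

\bibitem{LL}
D.~Li and H.~Li.
A simple algorithm breaking the 1/3 barrier for approximate Nash equilibria in bimatrix games.
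arXiv:2610.05317, 2026.

\bibitem{LLD}
H.~Li, D.~Li, and X.~Deng.
Discovering expert-level Nash equilibrium algorithms with large language models.
arXiv preprint, 2025.

\bibitem{LMM}
R.~Lipton, E.~Markakis, and A.~Mehta.
Playing large games using simple strategies.
In \emph{Proceedings of EC}, pages 36--41, 2003.

\bibitem{MS}
D.~Monderer and L.~S. Shapley.
Fictitious play property for games with identical interests.
\emph{Journal of Economic Theory}, 68(1):258--265, 1996.

\bibitem{Nash}
J.~Nash.
Non-cooperative games.
\emph{Annals of Mathematics}, 54(2):286--295, 1951.

\bibitem{Rub}
A.~Rubinstein.
Settling the complexity of computing approximate two-player Nash equilibria.
In \emph{Proceedings of FOCS}, pages 258--265, 2016.

\bibitem{SJF}
A.~Soleymani, P.~Jaillet, and G.~Farina.
Breaking the 1/3 barrier for approximate Nash equilibria in symmetric bimatrix games.
arXiv:2610.25524, 2026.

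\bibitem{TDF}
J.~Tang, S.~Ding, and C.~Fang.
Breaking the one-player extension barrier: history-aware repair for multiplayer approximate Nash equilibria.
arXiv:2611.06076, 2026.

\bibitem{TS}
H.~Tsaknakis and P.~G. Spirakis.
An optimization approach for approximate Nash equilibria.
\emph{Internet Mathematics}, 5(4):365--382, 2008.

\end{thebibliography}

\end{document}
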